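\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introdefinition}[introtheorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
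\newcommand{\cM}{\mathcal M}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\dia}{dia}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator*{\colim}{colim}

\title[Weight Structures of Infinite Depth]{Weight Structures of Infinite Depth:\\ Rigidity and Reconstruction}
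\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a countable stable $\infty$-category with a bounded (weak) weight structure of infinite depth can be reconstructed from its homotopy category. Every exact equivalence out of the homotopy category lifts to an equivalence of $\infty$-categories, uniquely up to equivalence, and natural transformations lift as well. Infinite depth means that the maps between two given objects are detected on an object of arbitrarily high connectivity.

For the sphere this gives a proof of Schwede's rigidity theorem that involves no Toda brackets, together with a strengthening: every exact self-equivalence of the homotopy category of finite spectra is a suspension, and the graded center of this category is the ring of stable stems. We also obtain rigidity for modules over $\MU$ and $\BP$, for genuine $G$-spectra for every finite group $G$, and for $p$-complete local systems of spectra on a connected countable space.

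The proof uses cell structures with a gap to encode the arrows of a stable $\infty$-category as objects built from its homotopy category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A weight structure presents a stable $\infty$-category as being assembled from cells, and under suitable hypotheses the cells determine everything. By a theorem of Sosnilo \cite{Sos19}, a bounded weight structure can be recovered from its heart. Nikolaus and P\"utzst\"uck \cite{NP26} have extended this to unbounded weight structures that are complete in one of several senses. In all of these results the heart is remembered as an additive $\infty$-category. For modules over a connective ring spectrum $R$, this amounts to knowing $R$ with all of its coherence data.

The triangulated homotopy category retains far less, and in general it is not enough. Franke \cite{Fra96} proposed algebraic models for the homotopy categories of many non-algebraic stable $\infty$-categories, and these were constructed in great generality by Patchkoria and Pstr\k{a}gowski \cite{PP21}. For example, if $n\geq 1$ and $p$ is large compared to $n$, then the homotopy category of $\BP\langle n\rangle$-modules is equivalent, as a triangulated category, to the derived category of a differential graded ring.

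In the other direction there is Schwede's rigidity theorem \cite{Sch07}: the triangulated stable homotopy category has only one model. Analogues have been proved $K$-locally at the prime $2$ by Roitzheim \cite{Roi07}, and $2$-locally for $G$-spectra by Patchkoria \cite{Pat16}. These proofs rest on specific relations in the stable stems. They produce some equivalence of models, but they do not show that it induces the given equivalence of homotopy categories. One would like to know:
\begin{quote}
\emph{Which property of a stable $\infty$-category allows it to be reconstructed from its homotopy category, compatibly with a given equivalence?}
\end{quote}
We show that the following condition on weights is sufficient.

\begin{introdefinition}[Definition \ref{def:deep}]
Let $\cC$ be a stable $\infty$-category and $\cC_{\geq 0}\subseteq \cC$ a full subcategory closed under finite colimits and extensions, for instance the connective part of a weight structure. Put $\cC_{\geq n}=\Sigma^n\cC_{\geq 0}$. We say that $\cC$ has \emph{infinite depth}, or is \emph{deep}, if
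\begin{enumerate}
\item for every $X\in\cC$ we have $[X,\cC_{\geq n}]=0$ for $n\gg 0$, and
\item for all $X,Y\in\cC$ and $n\in\Z$ there is a map $W\to X$ with $W\in\cC_{\geq n}$ for which $[X,Y]\to[W,Y]$ is injective.
\end{enumerate}
\end{introdefinition}

The first condition holds for every bounded weight structure, and for every bounded weak weight structure in the sense of \cite{NP26}. For countable $\cC$, the second one says that the Postnikov truncations $\tau_{<n}X\in\Ind(\cC)$ admit no nonzero maps to objects of $\cC$ (Proposition \ref{prop:depth}). The model case is the theorem of Margolis \cite{Mar74} and Lin \cite{Lin76} that $\hom(\F_p,\Sph)=0$. In \cite[Section 10]{NP26} this vanishing appears as a defect: it makes the finite $p$-complete spectra infinitely connective for the Anderson weight structure, so that the weight completion loses them. Here it is the source of rigidity. Our main result reads as follows.

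\begin{introtheorem}[Theorem \ref{thm:nat}, Theorem \ref{thm:main}]\label{intro:main}
Let $\cC$ be a countable deep stable $\infty$-category.
\begin{enumerate}
\item $\cC$ is \emph{strongly rigid}: for every stable $\infty$-category $\cD$, every exact equivalence $h\cC\to h\cD$ is isomorphic as an exact functor to $hF$ for an equivalence $F\colon \cC\to\cD$, and $F$ is unique up to equivalence.
\item If $G\colon\cC\to\cC$ is exact and of bounded below amplitude, then every natural transformation $\id\to hG$ on $h\cC$ is induced by a natural transformation $\id\to G$ on $\cC$.
\end{enumerate}
\end{introtheorem}

In particular, for a countable deep category with a bounded weight structure, the triangulated category determines the heart as an $\infty$-category, and hence determines all the completions constructed in \cite{NP26}. It also determines invariants such as algebraic $K$-theory.

\subsection*{Examples and Applications}

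For ring spectra the hypothesis takes a form that explains its name.

\begin{introtheorem}[Proposition \ref{prop:rings}, Theorem \ref{thm:arith}]\label{intro:rings}
Let $R$ be a connective ring spectrum with countable homotopy groups. The following categories are strongly rigid.
\begin{enumerate}
\item $\Perf(R)$, if $\hom_R(\pi_0R,R)=0$.
\item The category of perfect $R$-modules of $p$-power torsion, if $\hom_\Sp(\F_p,R)=0$.
\item $\Perf(R)$, if $\hom_\Sp(\F_p,R)=0$ for all $p$, the groups $\pi_nR$ are finitely generated modules over a subring $\Lambda\subsetneq\Q$, and $R\otimes\Q$ is a semisimple algebra concentrated in degree $0$.
\end{enumerate}
\end{introtheorem}

The sphere falls under (3), where the required facts are the Lin--Margolis theorem and Serre's finiteness theorem. No other information about its homotopy groups is used.

\begin{introcorollary}[Corollary \ref{cor:sphere}]\label{intro:sphere}
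The $\infty$-category $\Sp^\omega$ of finite spectra is strongly rigid. Moreover:
\begin{enumerate}
\item Every exact self-equivalence of $h\Sp^\omega$ is isomorphic to a power of the suspension.
\item For a finite spectrum $Z$, the natural transformations $X\to Z\otimes X$ on $h\Sp^\omega$ are in bijection with $\pi_0Z$. In particular, the graded center of $h\Sp^\omega$ is $\pi_*\Sph$.
\end{enumerate}
The same holds $p$-locally.
\end{introcorollary}

This contains the $\infty$-categorical form of Schwede's theorem. To our knowledge (1) and (2) are new. The description of the center is one of the immediate consequences of Freyd's generating hypothesis \cite{Fre66}, and we obtain it unconditionally.

\begin{introcorollary}[Corollary \ref{cor:examples}]\label{intro:examples}
Let $\cE$ be one of the following $\infty$-categories:
\begin{enumerate}
\item modules over $\MU$ or over $\BP$;
\item genuine $G$-spectra for a finite group $G$, integrally or localized at any prime;
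\item $p$-complete local systems of spectra on a connected space with countable homotopy groups.
\end{enumerate}
Then every exact equivalence $h\cE\simeq h\cM$, with $\cM$ cocomplete and stable, agrees on compact objects with an equivalence $\cE\simeq\cM$.
\end{introcorollary}

Thus $\BP$ is rigid at every prime, although its truncations $\BP\langle n\rangle$ with $n\geq 1$ are not rigid at large primes. Case (2) should be compared with the $2$-local theorem of \cite{Pat16}, which is formulated for $G$-equivariant model categories. We neither assume nor produce an equivariant structure on $\cM$.

\subsection*{Arrows as Objects}

Given a map $u\colon Y\to Z$ in $\cC$, attach cells of dimension $\geq n$ to $Y$ until the result looks like $Z$ in high degrees. This gives a factorization $Y\to E_n(u)\to Z$ in $\Ind(\cC)$. For large $n$ the object $E_n(u)$ remembers the whole arrow. The source is its part of low weight, which is functorial because a gap separates it from the other cells. The target is recovered by depth, since every map from $E_n(u)$ to an object of $\cC$ extends uniquely over $Z$. As a result, a homotopy class of maps $E_n(u)\to E_n(u')$ is the same as a morphism in $h\Ar(\cC)$, that is, a square \emph{together with} a homotopy.

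On the other hand, $E_n(u)$ can be described in terms of $h\cC$. Hence $h\cC$ determines $h\Ar(\cC)$. Since $\Ar(\cC)$ is deep again, we can iterate and recover cubes of all dimensions. Finally, a single infinite cube suffices to present $\cC$.

Several ingredients have precedents. Towers of iterated arrow categories as a substitute for an enhancement are due to Keller \cite{Kel91}. Sequential colimits without phantom maps are studied through the homotopy category by Krause \cite{Kra20}. The passage from diagrams on posets to a functor of $\infty$-categories is close to Arlin's work on prederivators \cite{Arl20}. Encoding a diagram in a single object is a familiar device in module theory, as in \cite{Cor69}. The new point is that infinite depth forces the entire tower of arrow categories to be visible in the homotopy category.

All our categories come with enhancements. We therefore do not prove Margolis's uniqueness conjecture \cite{Mar83}, which concerns compactly generated triangulated categories without a given model; see \cite[Section 7]{CNS26} for a recent account. We also do not know whether countability can be omitted.

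\subsection*{Outline of the Sections}

Section \ref{sec:depth} defines infinite depth, gives its equivalent forms, and shows that it passes to arrow categories.

Section \ref{sec:arrows} contains the main construction. Theorem \ref{thm:encode} embeds $h\Ar(\cC)$ into a category built from $h\cC$, and we deduce that equivalences and natural transformations lift to arrow categories.

Section \ref{sec:lift} iterates this and proves Theorem \ref{intro:main}.

Section \ref{sec:rings} verifies depth for module categories, and Section \ref{sec:arith} adds the rational information that is needed for the sphere. Together they prove Theorem \ref{intro:rings}.

Section \ref{sec:applications} deduces Corollaries \ref{intro:sphere} and \ref{intro:examples}.

Appendix \ref{sec:app} records the presentation of an $\infty$-category as the localization of a poset, in the form that we use.

\subsection*{Notational Conventions}

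\begin{itemize}
\item We write $h\cC$ for the homotopy category, $[X,Y]$ for its sets of morphisms, $\hom(X,Y)$ for mapping spectra, and $Z/Y$ for the cofiber of a map $Y\to Z$. Indexing is homological.
\item A stable $\infty$-category $\cC$ is \emph{countable} if $h\cC$ has countably many isomorphism classes of objects and all groups $[X,Y]$ are countable. It is then equivalent to a quasi-category with countably many simplices \cite[Proposition 5.4.1.2]{HTT}.
\item $\Ar(\cC)=\Fun(\Delta^1,\cC)$ is the arrow category, and $\dia\colon h\Ar(\cC)\to\Fun([1],h\cC)$ takes underlying diagrams. This functor is full, essentially surjective and conservative.
\item An exact functor of triangulated categories comes with an isomorphism relating the two suspensions. An \emph{exact} natural transformation is one that respects these isomorphisms.
\item A tower of abelian groups $(A_j)$ is \emph{pro-zero} if for each $i$ the map $A_j\to A_i$ vanishes for some $j\geq i$.
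\item Ring spectra are $\mathbb E_1$-rings. Abelian groups are identified with their Eilenberg--Mac Lane spectra.
\end{itemize}

\section{Connectivity structures of infinite depth}\label{sec:depth}

In this section we introduce our hypothesis and reformulate it in two ways. One form is visibly a property of the triangulated category, and the other is easy to verify in examples. We use the language of connectivity structures from \cite{BL24} and \cite[Section 2]{NP26}.

\begin{definition}
A \emph{connectivity structure} on a small stable $\infty$-category $\cC$ is a full subcategory $\cC_{\geq0}$ closed under finite colimits and extensions. We put $\cC_{\geq n}=\Sigma^n\cC_{\geq0}$, and we call a map \emph{$n$-connected} if its cofiber lies in $\cC_{\geq n}$. An exact functor $G\colon \cC\to\cC$ has \emph{bounded below amplitude} if $G(\cC_{\geq0})\subseteq\cC_{\geq-a}$ for some $a$.
\end{definition}

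The subcategory $\cC_{\geq0}$ generates a $t$-structure on $\Ind(\cC)$ by \cite[Proposition 1.4.4.11]{HA}. Its connective part is closed under colimits, and
\[
\Ind(\cC)_{<n}=\{K\mid [W,K]=0\text{ for all }W\in\cC_{\geq n}\}.
\]
The truncations $\tau_{\geq n}$ and $\tau_{<n}$ always refer to this $t$-structure.

\begin{definition}\label{def:deep}
A connectivity structure on $\cC$ has \emph{infinite depth}, and $\cC$ is called \emph{deep}, if the following hold.
\begin{enumerate}[(D1)]
\item For every $X\in\cC$ there is an $n$ with $[X,\cC_{\geq n}]=0$.
\item For all $X,Y\in\cC$ and $n\in\Z$ there is a map $W\to X$ with $W\in\cC_{\geq n}$ such that $[X,Y]\to[W,Y]$ is injective.
\end{enumerate}
\end{definition}

\begin{observation}\label{obs:transport}
Let $\Phi\colon h\cC\to h\cD$ be an exact equivalence. The essential image of $\cC_{\geq0}$ is a connectivity structure on $\cD$, for which $\Phi$ preserves and reflects $n$-connected maps. If $\cC$ is countable and deep, then so is $\cD$.
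\end{observation}

\begin{lemma}\label{lem:cells}
Let $\cC$ be countable, $X\in\cC$ and $n\in\Z$. There is a sequence $X=K_0\to K_1\to\cdots$ in $\cC$ such that each $W_j=\fib(X\to K_j)$ lies in $\cC_{\geq n}$, and
\[
\colim_j W_j\simeq\tau_{\geq n}X,\qquad \colim_jK_j\simeq\tau_{<n}X .
\]
\end{lemma}
\begin{proof}
We let $K_{j+1}$ be the cofiber of a map $V_j\to K_j$ with $V_j\in\cC_{\geq n}$. For each $i$ there are only countably many maps from objects of $\cC_{\geq n}$ to $K_i$, up to isomorphism. By a diagonal enumeration we can choose the $V_j$ so that each of these maps is killed at some later stage. Then $\colim K_j\in\Ind(\cC)_{<n}$. Each $W_j$ is an iterated extension of $V_0,\dots,V_{j-1}$, so it lies in $\cC_{\geq n}$, and $\colim W_j$ is $n$-connective.
\end{proof}

\begin{proposition}\label{prop:depth}
For a connectivity structure on a countable $\cC$, the following are equivalent.
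\begin{enumerate}
\item Condition \textup{(D2)} holds.
\item For all $X,Y\in\cC$, all $n$, and every sequence as in Lemma \ref{lem:cells}, the tower $([K_j,Y])_j$ is pro-zero.
\item $\hom(\tau_{<n}X,Y)=0$ for all $X,Y\in\cC$ and all $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (1) and fix $i$. Choose $W\to K_i$ with $W\in\cC_{\geq n}$ such that $[K_i,Y]\to[W,Y]$ is injective. The composite $W\to\tau_{<n}X$ is null. Since $W$ is compact, $W\to K_j$ is null for some $j\geq i$. Hence $[K_j,Y]\to[K_i,Y]$ vanishes, which gives (2). Conversely, if $[K_j,Y]\to[X,Y]$ vanishes, then $[X,Y]\to[W_j,Y]$ is injective, so (2) implies (1).

By the Milnor sequence, (3) says that $\lim$ and $\lim^1$ of all the towers in (2) vanish. This is true for pro-zero towers. Conversely, a tower of countable abelian groups with $\lim^1=0$ satisfies the Mittag-Leffler condition by a theorem of Gray \cite{Gra66}, and a Mittag-Leffler tower with vanishing limit is pro-zero.
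\end{proof}

We give $\Ar(\cC)$ the pointwise connectivity structure. A map in $\Ar(\cC)$ is then $n$-connected if and only if both of its components are. For arrows $u\colon Y\to Z$ and $u'\colon Y'\to Z'$ there is a fiber sequence
\begin{equation}\label{eq:arrow}
\hom(u,u')\to\hom(Y,Y')\oplus\hom(Z,Z')\to\hom(Y,Z').
\end{equation}

\begin{lemma}\label{lem:ar-deep}
If $\cC$ is countable and deep, then so is $\Ar(\cC)$.
\end{lemma}
\begin{proof}
Countability and (D1) follow from \eqref{eq:arrow}. We have $\Ind(\Ar(\cC))\simeq\Ar(\Ind(\cC))$ by \cite[Proposition 5.3.5.15]{HTT}. The source and target functors preserve connective objects, and so do their left adjoints $W\mapsto \id_W$ and $W\mapsto(0\to W)$. They are therefore $t$-exact, and $\tau_{<n}u=(\tau_{<n}Y\to\tau_{<n}Z)$. Now \eqref{eq:arrow} shows that condition (3) of Proposition \ref{prop:depth} passes from $\cC$ to $\Ar(\cC)$.
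\end{proof}

The next lemma is a first example of how a gap in the weights is used. It will free us from keeping track of suspensions.

\begin{lemma}\label{lem:suspension}
Let $\cC$ be deep and let $\Phi,\Psi\colon h\cC\to h\cD$ be exact equivalences. Then every natural transformation $\alpha\colon\Phi\to\Psi$ of the underlying functors is exact.
\end{lemma}
\begin{proof}
We suppress the suspension isomorphisms and show that $\alpha_{\Sigma Y}=\Sigma\alpha_Y$. By (D1) and (D2), transported along $\Phi$ and $\Psi$, we can choose $a\colon W\to\Sigma Y$ such that $[\Sigma\Phi Y,\Psi W]=0$ and such that precomposition with $\Phi(a)$ is injective on $[\Sigma\Phi Y,\Sigma\Psi Y]$. Complete $a$ to a distinguished triangle $Y\to E\to W\to\Sigma Y$, and extend $(\alpha_Y,\alpha_E)$ to a map $(\alpha_Y,\alpha_E,\beta)$ between its images under $\Phi$ and $\Psi$. The difference $\beta-\alpha_W$ vanishes on $\Phi E$. It therefore factors through $\Sigma\Phi Y$, and so it is zero. Consequently
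\[
\Sigma\alpha_Y\circ\Phi(a)=\Psi(a)\circ\alpha_W=\alpha_{\Sigma Y}\circ\Phi(a),
\]
and we can cancel $\Phi(a)$.
\end{proof}

\section{Arrows as objects}\label{sec:arrows}

Throughout this section $\cC$ and $\cD$ are countable and deep. Our goal is to describe $h\Ar(\cC)$ in terms of the ordinary category $h\cC$ and its classes of $n$-connected maps.

Let $\PSh(h\cC)$ be the category of presheaves of sets on $h\cC$. For $E\in\Ind(\cC)$ we write $yE=[-,E]\in\PSh(h\cC)$. The functor $y$ preserves filtered colimits. A functor $\Phi\colon h\cC\to h\cD$ induces, by left Kan extension, a colimit preserving functor $\Phi_*$ on presheaves with $\Phi_*yX=y\Phi X$ for $X\in\cC$. We use the same symbol for its extension to pro-objects.

\begin{construction}\label{con:E}
For an arrow $u\colon Y\to Z$ in $\cC$ and $n\in\Z$, put
\[
E_n(u)=\fib\bigl(Z\to\tau_{<n}(Z/Y)\bigr)\in\Ind(\cC).
\]
This gives a functorial factorization $Y\to E_n(u)\to Z$ of $u$ with $E_n(u)/Y=\tau_{\geq n}(Z/Y)$, and natural transition maps $t\colon E_m(u)\to E_n(u)$ for $m\geq n$. We obtain a functor
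\[
\bE\colon h\Ar(\cC)\to\Pro(\PSh(h\cC)),\qquad \bE(u)=(yE_n(u))_n .
\]
We have $\bE(\id_Y)=yY$. The canonical maps $\id_Y\to u\to\id_Z$ induce the structure maps $yY\to\bE(u)\to yZ$.
\end{construction}

The factorization can be recognized in the homotopy category.

\begin{lemma}\label{lem:recognize}
A factorization $Y\to E\to Z$ of $u$ in $\Ind(\cC)$ is equivalent to $Y\to E_n(u)\to Z$ if and only if the following hold.
\begin{enumerate}
\item $E$ is the colimit of a sequence $Y=E^0\to E^1\to\cdots$ in $\cC$ in which every $Y\to E^j$ is $n$-connected.
\item The map $[W,E]\to[W,Z]$ is surjective for $W\in\cC_{\geq n}$ and injective for $W\in\cC_{\geq n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the long exact sequence, (2) is equivalent to $Z/E\in\Ind(\cC)_{<n}$. Condition (1) implies $E/Y\in\Ind(\cC)_{\geq n}$. Together they identify $E/Y\to Z/Y\to Z/E$ with the truncation sequence of $Z/Y$, and hence $E$ with $E_n(u)$, under $Y$ and over $Z$. Conversely, $E_n(u)$ satisfies (1) with $E^j=\fib(Z\to K_j)$, where $(K_j)$ is a sequence for $Z/Y$ as in Lemma \ref{lem:cells}.
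\end{proof}

\begin{theorem}\label{thm:encode}
Let $u\colon Y\to Z$ and $u'\colon Y'\to Z'$ be arrows in $\cC$. If $[Y,\cC_{\geq n-1}]=0$ and $m\geq n$, then
\[
[u,u']\to\Hom\bigl(yE_m(u),yE_n(u')\bigr),\qquad f\mapsto y\bigl(t\circ E_m(f)\bigr),
\]
is a bijection. In particular, $\bE$ is fully faithful.
\end{theorem}
\begin{proof}
Choose a sequence $(K_j)$ for $Z/Y$ and the integer $m$ as in Lemma \ref{lem:cells}, and put $E^j=\fib(Z\to K_j)$. Then $E^j/Y\in\cC_{\geq m}$ and $\colim E^j=E_m(u)$. Write $E'=E_n(u')$, and consider the arrows
\[
e^j=(Y\to E^j),\qquad e'=(Y'\to E')
\]
in $\Ind(\cC)$, with their maps $e^j\to u$ and $e'\to u'$. We claim that all three maps in
\begin{equation}\label{eq:zigzag}
[u,u']\longrightarrow\lim_j\,[e^j,u']\longleftarrow\lim_j\,[e^j,e']\longrightarrow\lim_j\,[E^j,E']
\end{equation}
are bijective.

The cofiber of $e^j\to u$ is $(0\to K_j)$, and $\hom((0\to K_j),u')=\hom(K_j,Z')$. We get exact sequences
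\[
[K_j,Z']\to[u,u']\to[e^j,u']\to[K_j,\Sigma Z'].
\]
Both outer towers are pro-zero by Proposition \ref{prop:depth}. So the first map in \eqref{eq:zigzag} is bijective.

The cofiber of $e'\to u'$ is $(0\to K')$ with $K'=\tau_{<n}(Z'/Y')$, and $\hom(e^j,(0\to K'))=\hom(E^j/Y,K')$. Since $E^j/Y\in\cC_{\geq m}\subseteq\cC_{\geq n}$, the groups $\pi_0$ and $\pi_1$ of this spectrum vanish. Hence $[e^j,e']\to[e^j,u']$ is bijective for each $j$.

Finally, \eqref{eq:arrow} gives a fiber sequence
\[
\hom(e^j,e')\to\hom(E^j,E')\to\hom(Y,E'/Y').
\]
The object $E'/Y'$ is a sequential colimit of objects of $\cC_{\geq n}$, and $Y$ is compact with $[Y,\cC_{\geq n-1}]=0$. So $\pi_0$ and $\pi_1$ of the last term vanish, and $[e^j,e']\to[E^j,E']$ is bijective for each $j$.

Since $yE_m(u)=\colim yE^j$, the last term of \eqref{eq:zigzag} is $\Hom(yE_m(u),yE')$. For $f\colon u\to u'$, functoriality of the factorization provides a lift $e^j\to e'$ of $e^j\to u\to u'$ whose target component is the restriction of $t\circ E_m(f)$. Thus the composite bijection is the stated map.

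These bijections are compatible with the transition maps in $m$ and $n$. By (D1) they are available for all large $n$, so $\bE$ is fully faithful.
\end{proof}

\begin{observation}\label{obs:components}
Applied to $[\id_Y,u']=[Y,Y']$ and $[u,\id_{Z'}]=[Z,Z']$, the theorem shows that the components $f_Y$ and $f_Z$ of a map $f\colon u\to u'$ can be read off from $\bE(f)$. They are the unique maps making the diagram
\[
\begin{array}{ccccc}
yY&\to&\bE(u)&\to&yZ\\
\downarrow&&\downarrow&&\downarrow\\
yY'&\to&\bE(u')&\to&yZ'
\end{array}
\]
commute. The same holds with the middle vertical map replaced by $yE_m(u)\to yE_n(u')$, provided that $m\geq n$ and that $[Y,\cC_{\geq n-1}]=0$.
\end{observation}

We now use the embedding $\bE$ to lift equivalences. The triangulation plays no role in this.

\begin{definition}
An equivalence of ordinary categories $\Phi\colon h\cC\to h\cD$ is \emph{cellular} if it preserves and reflects $n$-connected maps for every $n$.
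\end{definition}

Since $W\in\cC_{\geq n}$ if and only if $0\to W$ is $n$-connected, a cellular equivalence identifies $\cC_{\geq n}$ with $\cD_{\geq n}$.

\begin{proposition}\label{prop:lift-equiv}
For every cellular equivalence $\Phi\colon h\cC\to h\cD$ there is a cellular equivalence $\Phi^{\to}\colon h\Ar(\cC)\to h\Ar(\cD)$ with $\dia\circ\,\Phi^\to=\Fun([1],\Phi)\circ\dia$.
\end{proposition}
\begin{proof}
For each arrow $u\colon Y\to Z$ in $\cC$ choose an arrow $v\colon\Phi Y\to\Phi Z$ in $\cD$ representing the image of its homotopy class, and put $\Phi^\to(u)=v$. We construct an isomorphism
\[
\theta_u\colon\Phi_*\bE(u)\cong\bE(v)\qquad\text{under $y\Phi Y$ and over $y\Phi Z$.}
\]

First fix $n$, and write $E_n(u)=\colim E^j$ as in Lemma \ref{lem:recognize}(1). Choosing representatives, we lift $\Phi E^0\to\Phi E^1\to\cdots$ to a sequence in $\cD$. Let $E''\in\Ind(\cD)$ be its colimit, so that $yE''\cong\Phi_*yE_n(u)$. By the Milnor sequence, the compatible classes $\Phi E^j\to\Phi Z$ are induced by a map $E''\to\Phi Z$. The composite $\Phi Y\to E''\to\Phi Z$ is homotopic to $v$. As $\Phi$ is cellular, the resulting factorization of $v$ satisfies both conditions of Lemma \ref{lem:recognize}. We obtain an isomorphism $\theta'_n\colon\Phi_*yE_n(u)\cong yE_n(v)$ under $y\Phi Y$ and over $y\Phi Z$.

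Next we make these isomorphisms compatible. Choose $n_0$ with $[\Phi Y,\cD_{\geq n_0-1}]=0$ and put $\theta_{n_0}=\theta'_{n_0}$. Suppose that $\theta_n$ has been defined for some $n\geq n_0$. By Theorem \ref{thm:encode} there is a unique $g\in[v,v]$ with
\[
\theta_n\circ\Phi_*(yt)\circ(\theta'_{n+1})^{-1}=y\bigl(t\circ E_{n+1}(g)\bigr)\colon yE_{n+1}(v)\to yE_n(v).
\]
The left side is a map under $y\Phi Y$ and over $y\Phi Z$. By Observation \ref{obs:components} both components of $g$ are identities, so $g$ is invertible. Then $\theta_{n+1}=yE_{n+1}(g)\circ\theta'_{n+1}$ is an isomorphism under $y\Phi Y$ and over $y\Phi Z$, and it is compatible with $\theta_n$. The $\theta_n$ define $\theta_u$.

For $f\colon u\to u'$ we let $\Phi^\to(f)$ be the unique map with
\[
\bE(\Phi^\to(f))=\theta_{u'}\circ\Phi_*\bE(f)\circ\theta_u^{-1}.
\]
This defines a functor. It is fully faithful because $\Phi_*$ and both functors $\bE$ are. By Observation \ref{obs:components} the components of $\Phi^\to(f)$ are $\Phi(f_Y)$ and $\Phi(f_Z)$, which gives the compatibility with $\dia$. Since $\dia$ is full and conservative, $\Phi^\to$ is essentially surjective. It is cellular because connectivity is tested on components.
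\end{proof}

\begin{proposition}\label{prop:lift-nat}
Let $G\colon\cC\to\cC$ be exact and of bounded below amplitude, and let $\alpha\colon\id\to hG$ be a natural transformation on $h\cC$. There is a natural transformation $\alpha^\to\colon\id\to h\Ar(G)$ on $h\Ar(\cC)$ whose value at $u\colon Y\to Z$ has components $\alpha_Y$ and $\alpha_Z$.
\end{proposition}
\begin{proof}
We also write $G$ for the colimit preserving extension to $\Ind(\cC)$. If $G(\cC_{\geq0})\subseteq\cC_{\geq-a}$, then $G\tau_{\geq n+a}$ takes $n$-connective values. This gives natural maps $G\tau_{\geq n+a}\to\tau_{\geq n}G$ over $G$, and hence natural maps $GE_{n+a}(u)\to E_n(Gu)$ that are compatible in $n$.

For $E\in\Ind(\cC)$ the canonical map $(hG)_*yE\to yGE$ is an isomorphism, since this holds on $\cC$ and both sides preserve filtered colimits. Moreover, $\alpha$ induces a natural transformation $\id\to(hG)_*$ on presheaves. Altogether we get a map
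\[
\bE(u)\to(hG)_*\bE(u)\to\bE(Gu)
\]
which is natural in $u\in h\Ar(\cC)$. By Theorem \ref{thm:encode} it comes from a unique natural map $\alpha^\to_u\colon u\to Gu$. For $u=\id_Y$ this is $\alpha_Y$. Naturality for $\id_Y\to u\to\id_Z$ then identifies the components in general.
\end{proof}

\section{Lifting to \texorpdfstring{$\infty$}{infinity}-categories}\label{sec:lift}

We now iterate the results of the previous section and prove Theorem \ref{intro:main}. To pass from cubes to functors, we present all of $\cC$ by one cube of infinite dimension.

\begin{construction}\label{con:cube}
Let $\cC$ be a countable stable $\infty$-category, modeled by a quasi-category with countably many simplices. Let $\pi\colon P\to\cC$ be the localization of Proposition \ref{prop:poset}. The poset $P$ is countably infinite, and each element has finitely many predecessors. So we can enumerate it as $p_0,p_1,\dots$ in such a way that $p_i\leq p_j$ implies $i\leq j$.

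Let $Q$ be the poset of finite subsets of $\N$, and let $Q_n\subseteq Q$ consist of the subsets of $\{0,\dots,n-1\}$. Then $Q_{n+1}=Q_n\times[1]$, and the inclusion $Q_n\subseteq Q_{n+1}$ is that of $Q_n\times\{0\}$. We regard $P$ as a full subposet of $Q$ via $p\mapsto\{i\mid p_i\leq p\}$, and put $P_n=P\cap Q_n$. Let $\bX\colon Q\to\cC$ be the left Kan extension of $\pi$. It is given by the finite colimits
\[
\bX(A)=\colim_{p\in P,\ p\subseteq A}\pi(p).
\]
By this formula, $\bX_n=\bX|_{Q_n}$ is left Kan extended from $P_n$.

We write $\cC^{(n)}=\Fun(Q_n,\cC)$, so that $\cC^{(n+1)}=\Ar(\cC^{(n)})$. The object $\bX_{n+1}$ is an arrow in $\cC^{(n)}$ with source $\bX_n$. If $\cC$ is deep, then all $\cC^{(n)}$ are countable and deep by Lemma \ref{lem:ar-deep}.
\end{construction}

\begin{lemma}\label{lem:kan}
Let $\cD$ be stable. A diagram $\bY\colon Q_n\to\cD$ is left Kan extended from $P_n$ if and only if $[\bY,\bZ]=0$ for every $\bZ\colon Q_n\to\cD$ that vanishes on $P_n$.
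\end{lemma}
\begin{proof}
Let $i\colon P_n\to Q_n$ be the inclusion. The condition is necessary by adjunction. Conversely, the cofiber $\bZ$ of $i_!i^*\bY\to\bY$ vanishes on $P_n$. If $\bY\to\bZ$ is null, then $\bZ$ is a retract of $\Sigma i_!i^*\bY$. But $[\Sigma i_!i^*\bY,\bZ]=0$, so $\bZ=0$.
\end{proof}

\begin{theorem}\label{thm:cellular}
Let $\cC$ and $\cD$ be countable and deep. Every cellular equivalence $\Phi\colon h\cC\to h\cD$ is isomorphic to $hF$ for an equivalence $F\colon\cC\to\cD$.
\end{theorem}
\begin{proof}
Using Proposition \ref{prop:lift-equiv}, define cellular equivalences $\Phi_n\colon h\cC^{(n)}\to h\cD^{(n)}$ by $\Phi_0=\Phi$ and $\Phi_{n+1}=(\Phi_n)^\to$. By induction on $n$, the functor $\Phi_n$ acts on the underlying diagrams $Q_n\to h\cC$, and on maps between them, by composition with $\Phi$.

Put $\bY_n=\Phi_n(\bX_n)$. The source of the arrow $\bY_{n+1}$ is $\bY_n$, so these diagrams assemble to a diagram $\bY\colon Q\to\cD$. It has the following two properties.
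\begin{enumerate}[(a)]
\item The underlying diagram $Q\to h\cD$ of $\bY$ is the composite of that of $\bX$ with $\Phi$.
\item $\bY$ is left Kan extended from $P$. Indeed, the equivalence $\Phi_n$ preserves and reflects vanishing on $P_n$, so $\bY_n$ is left Kan extended from $P_n$ by Lemma \ref{lem:kan}.
\end{enumerate}

By (a), the restriction $\bY|_P$ inverts every map that $\pi$ inverts. Since $\pi$ is a localization, there is a functor $F\colon\cC\to\cD$ with $F\pi\simeq\bY|_P$. By (a) again, $hF$ and $\Phi$ become isomorphic after composition with $P\to h\cC$. The universal property of $\pi$, applied to the target $h\cD$, gives $hF\cong\Phi$. In particular $F$ preserves zero objects.

We check that $F$ preserves pushouts. Let $\sigma\colon J=[1]^2\to\cC$ be a pushout square, and let $J_0\subseteq J$ be the complement of the terminal vertex. By Proposition \ref{prop:poset}, the posets of chains $\sd J_0\subseteq\sd J$ embed as downward closed subsets of $P$, on which $\pi$ is given by $\sigma\circ\max$. Let $A_0\subseteq A$ in $Q$ be the sets of indices of their elements. The last vertex maps $\sd J_0\to J_0$ and $\sd J\to J$ are cofinal. Hence $\bX(A_0)\to\bX(A)$ is the map
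\[
\colim_{J_0}\sigma\to\colim_J\sigma ,
\]
which is an equivalence. By (a), the map $\bY(A_0)\to\bY(A)$ is an equivalence as well. By (b) it is the map $\colim_{J_0}F\sigma\to\colim_JF\sigma$. So $F\sigma$ is a pushout.

Thus $F$ is exact and induces an equivalence of homotopy categories. It is therefore an equivalence.
\end{proof}

\begin{theorem}\label{thm:nat}
Let $\cC$ be countable and deep, and let $G\colon\cC\to\cC$ be exact and of bounded below amplitude. Every natural transformation $\alpha\colon\id\to hG$ is induced by a natural transformation $\id\to G$.
\end{theorem}
\begin{proof}
Composition with $G$ is an exact endofunctor of $\cC^{(n)}$ of bounded below amplitude. Applying Proposition \ref{prop:lift-nat} repeatedly and evaluating at $\bX_n$, we obtain classes $a_n\in[\bX_n,G\bX_n]$. The class $a_{n+1}$ restricts to $a_n$, and the component of $a_n$ at $A\in Q_n$ is $\alpha_{\bX(A)}$.

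Since $\hom(\bX,G\bX)=\lim_n\hom(\bX_n,G\bX_n)$, the Milnor sequence provides a map $\bX\to G\bX$ inducing all $a_n$. Restricting to $P$ gives a map $\pi\to G\pi$. Composition with $\pi$ is fully faithful, so this comes from a natural transformation $\id\to G$. Its components are those of $\alpha$, because $\pi$ is essentially surjective.
\end{proof}

\begin{definition}
A small stable $\infty$-category $\cC$ is \emph{strongly rigid} if, for every stable $\cD$ and every exact equivalence $\Phi\colon h\cC\to h\cD$, there is an equivalence $F\colon\cC\to\cD$ with $hF\cong\Phi$ as exact functors, and $F$ is unique up to equivalence.
\end{definition}

\begin{theorem}\label{thm:main}
A countable deep stable $\infty$-category is strongly rigid.
\end{theorem}
\begin{proof}
By Observation \ref{obs:transport} we can make $\cD$ deep in such a way that $\Phi$ is cellular. Theorem \ref{thm:cellular} provides $F$ together with an isomorphism $hF\cong\Phi$, which is exact by Lemma \ref{lem:suspension}.

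Let $F'$ be another lift and put $G=F^{-1}F'$. Then $hG\cong\id$, so $G$ preserves $\cC_{\geq0}$. By Theorem \ref{thm:nat} this isomorphism lifts to a natural transformation $\id\to G$, which is an equivalence.
\end{proof}

Rigidity is usually stated for large categories, and that form follows at once.

\begin{corollary}\label{cor:large}
Let $\cC$ be idempotent complete and strongly rigid, let $\cM$ be a cocomplete stable $\infty$-category, and let $\Phi\colon h\Ind(\cC)\to h\cM$ be an exact equivalence. Then there is an equivalence $\Ind(\cC)\simeq\cM$ whose restriction to $h\cC$ is isomorphic to that of $\Phi$.
\end{corollary}
\begin{proof}
Compactness and generation can be tested in the homotopy category \cite[Proposition 1.4.4.1]{HA}. So $\cM\simeq\Ind(\cM^\omega)$, and $\Phi$ restricts to an exact equivalence $h\cC\to h\cM^\omega$. Lift it and apply $\Ind$.
\end{proof}

\section{Ring spectra of infinite depth}\label{sec:rings}

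Let $R$ be a connective ring spectrum with countable homotopy groups. Then $\Perf(R)$ is countable, and its connective objects form the connective part of a bounded weight structure. For a set of primes $\Pi$, let $\Perf(R)_\Pi$ be the full subcategory of those $X$ for which $\id_X$ is annihilated by a product of primes in $\Pi$. We equip it with the subcategory of connective modules. In general this is only a connectivity structure, which is one reason for the generality of Section \ref{sec:depth}.

\begin{proposition}\label{prop:rings}
Let $R$ be a connective ring spectrum with countable homotopy groups.
\begin{enumerate}
\item If $\hom_R(\pi_0R,R)=0$, then $\Perf(R)$ is deep.
\item If $\hom_\Sp(\F_p,R)=0$ for all $p\in\Pi$, then $\Perf(R)_\Pi$ is deep.
\end{enumerate}
In both cases the category is strongly rigid.
\end{proposition}
\begin{proof}
Condition (D1) holds because a perfect module is a retract of a finite cell module. We verify condition (3) of Proposition \ref{prop:depth}. Let $K=\tau_{<n}X$, regarded as an $R$-module. By a thick subcategory argument it suffices to show that $\hom_R(K,R)=0$.

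In case (1) we have $\pi_iK=[\Sigma^iR,K]=0$ for $i\geq n$. A module that is bounded above is the colimit of its Whitehead tower. So it lies in the localizing subcategory generated by the discrete modules, and hence in the one generated by $\pi_0R$. Therefore $\hom_R(K,R)=0$.

In case (2), every $x\in\pi_iK$ is annihilated by a product $N$ of primes in $\Pi$, and so extends to a map $\Sigma^iR/N\to K$. For $i\geq n$ this map is null, so $x=0$. Thus $K$ is bounded above with $\Pi$-torsion homotopy groups. As a spectrum it therefore lies in the localizing subcategory generated by the $\F_p$ with $p\in\Pi$, and $\hom_\Sp(K,R)=0$. By the bar resolution, $\hom_R(K,R)$ is the totalization of the spectra $\hom_\Sp(R^{\otimes k},\hom_\Sp(K,R))$, so it vanishes.

The last statement is Theorem \ref{thm:main}.
\end{proof}

\begin{example}\label{ex:regular}
Suppose that $\pi_*R$ contains arbitrarily long regular sequences of central homogeneous elements of positive degree. Such elements annihilate the module $\pi_0R$, so a regular sequence of length $m$ forces $\Ext^s_{\pi_*R}(\pi_0R,\pi_*R)=0$ for $s<m$. Hence all these groups vanish. The conditionally convergent universal coefficient spectral sequence \cite[Theorem IV.4.1]{EKMM} then gives $\hom_R(\pi_0R,R)=0$.

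This applies to $\MU$ and $\BP$, and more generally to every $\mathbb E_1$-ring with the same homotopy ring as one of them.
\end{example}

\begin{example}\label{ex:suspension}
Hopkins and Ravenel \cite{HR92} proved that the $p$-localization of every suspension spectrum is harmonic, that is, local with respect to $\bigoplus_{0\leq n<\infty}K(n)$. The spectrum $\F_p$ is acyclic for this theory. Hence $\hom_\Sp(\F_p,R)=0$ whenever the underlying spectrum of $R$ is a suspension spectrum, or the localization of one at a set of primes. For the sphere this is the Lin--Margolis theorem.
\end{example}

\begin{warning}
The category $\Sp^\omega$ itself is not deep. If $W$ is a finite $1$-connective spectrum, then every map $W\to\Sph$ has finite order, so $[\Sph,\Sph]\to[W,\Sph]$ is never injective. The next section deals with this.
\end{warning}

\section{Rationally semisimple ring spectra}\label{sec:arith}

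In this section we extend strong rigidity from the torsion modules to all perfect modules, under the assumption that the rational part is semisimple.

Fix a subring $\Lambda\subsetneq\Q$ and let $\widehat\Lambda=\lim_N\Lambda/N$. Let $\cD$ be a small stable $\infty$-category in which all groups $[X,Y]$ are finitely generated $\Lambda$-modules. We write $\cD_\tors$ for the full subcategory of objects whose identity has finite order, and define an exact functor
\[
\Gamma\colon\cD\to\Ind(\cD_\tors),\qquad \Gamma X=\fib(X\to X\otimes\Q)=\colim_k\Sigma^{-1}X/k!\,.
\]
On $\cD_\tors$ it is the inclusion. The presheaf $y\Gamma Y$ on $h\cD_\tors$ is the restriction of $[-,Y]$.

\begin{lemma}\label{lem:gamma}
Let $X,Y\in\cD$.
\begin{enumerate}
\item The map $\hom(X,Y)\to\hom(\Gamma X,\Gamma Y)$ is given on each homotopy group by the injection $A\to A\otimes_\Lambda\widehat\Lambda$. Its cofiber is rational.
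\item If $E$ is a sequential colimit of objects of $\cD_\tors$, then $[E,\Gamma Y]\to\Hom(yE,y\Gamma Y)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\hom(\Gamma X,\Gamma Y)=\hom(\Gamma X,Y)=\lim_k\hom(X,Y)/k!$. This gives (1), because the homotopy groups are finitely generated over $\Lambda$ and $\widehat\Lambda/\Lambda$ is a $\Q$-vector space. For $T\in\cD_\tors$ the groups $[T,Y]$ are finite, so (2) follows from the Milnor sequence.
\end{proof}

\begin{theorem}\label{thm:arith}
Let $R$ be a connective ring spectrum whose homotopy groups are finitely generated $\Lambda$-modules. Suppose that $\hom_\Sp(\F_p,R)=0$ for all primes $p$, and that $R\otimes\Q$ is a semisimple algebra concentrated in degree $0$. Put $\cC=\Perf(R)$.
\begin{enumerate}
\item For every exact $G\colon\cC\to\cC$, every natural transformation $\alpha\colon\id\to hG$ is induced by a natural transformation $\id\to G$.
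\item $\cC$ is strongly rigid.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:rings}, the category $\cC_\tors$ is countable and deep. Write $A=\End(R)$. Recall that an exact functor $H$ from $\cC$ to an idempotent complete stable $\infty$-category is determined by the object $HR$ with its $A$-action. Moreover, the spectrum of natural transformations $H\to H'$ is the spectrum of bimodule maps $\hom_{A\text{-}A}(A,\hom(HR,H'R))$.

\emph{Proof of (1).} The functor $G$ has bounded below amplitude, since $GR$ is bounded below and $R$ generates the connective modules under colimits. It preserves $\cC_\tors$, so by Theorem \ref{thm:nat} the restriction of $\alpha$ to torsion objects lifts. Extending the lift to $\Ind(\cC_\tors)$ and composing with $\Gamma$ gives a natural transformation $\widehat\alpha\colon\Gamma\to G\Gamma\simeq\Gamma G$. By Lemma \ref{lem:gamma}(2) we have $\widehat\alpha_X=\Gamma\alpha_X$, since both maps send $x\in[T,X]$ to $G(x)\circ\alpha_T$ for $T\in\cC_\tors$.

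Put $M=\hom(R,GR)$ and $\widehat M=\hom(\Gamma R,\Gamma GR)$. The obstruction to lifting $\widehat\alpha$ to a natural transformation $\id\to G$ lies in $\pi_0\hom_{A\text{-}A}(A,\widehat M/M)$. The bimodule $\widehat M/M$ is rational. The algebra $A\otimes\Q$ is finite-dimensional and semisimple over $\Q$, hence separable, so as a bimodule it is a retract of the free bimodule. Thus the obstruction group injects into $\pi_0(\widehat M/M)$. There the obstruction is the image of $\widehat\alpha_R=\Gamma\alpha_R$, which is zero. So $\widehat\alpha$ lifts, and the lift induces $\alpha$ because $\Gamma$ is faithful on homotopy categories.

\emph{Proof of (2).} Uniqueness of lifts follows from (1), as in the proof of Theorem \ref{thm:main}. For existence, let $\Phi\colon h\cC\to h\cD$ be an exact equivalence. Then $\cD$ is idempotent complete, it is generated by $\Phi R$ as a thick subcategory, and Lemma \ref{lem:gamma} applies to it.

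By Theorem \ref{thm:main}, the restriction of $\Phi$ to torsion objects lifts to an equivalence $F_\tors\colon\cC_\tors\to\cD_\tors$, which we extend to $\Ind$-objects. For $X\in\cC$ we have natural isomorphisms $yF_\tors\Gamma X\cong\Phi_*y\Gamma X\cong y\Gamma\Phi X$ of presheaves on $h\cD_\tors$. By Lemma \ref{lem:gamma}(2) they come from isomorphisms
\[
\gamma_X\colon F_\tors\Gamma X\cong\Gamma\Phi X
\]
in $h\Ind(\cD_\tors)$, natural in $X\in h\cC$. Together, $F_\tors$ and $\gamma_R$ give an equivalence of ring spectra $\End(\Gamma R)\simeq\End(\Gamma\Phi R)$. By naturality of $\gamma$, it restricts on $\pi_0$ to the isomorphism $\Phi\colon[R,R]\to[\Phi R,\Phi R]$.

The groups $\pi_iA$ are finite for $i>0$ and vanish for $i<0$. Hence Lemma \ref{lem:gamma}(1) shows that
\[
\End(R)\simeq\End(\Gamma R)\times_{\pi_0\End(\Gamma R)}\pi_0\End(R)
\]
as ring spectra, and likewise for $\Phi R$. We obtain an equivalence $\End(R)\simeq\End(\Phi R)$ compatible with the one above. It determines an equivalence $F\colon\cC\to\cD$ with $FR=\Phi R$, together with an equivalence $\Gamma F\simeq F_\tors\Gamma$ whose value at $R$ is $\gamma_R^{-1}$. Composing with $\gamma$ gives isomorphisms
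\[
\beta_X\in[\Gamma FX,\Gamma\Phi X]=[FX,\Phi X]\otimes_\Lambda\widehat\Lambda,
\]
natural in $X\in h\cC$, with $\beta_R=\id$. It remains to show that $\beta_X\in[FX,\Phi X]$.

The restriction of $\beta$ to $h\cC_\tors$ commutes with suspension by Lemma \ref{lem:suspension}. By naturality and Lemma \ref{lem:gamma}(2), this restriction determines $\beta$. So $\beta_{\Sigma X}=\Sigma\beta_X$ for all $X$. Consider the image
\[
\bar\beta_X\in[FX,\Phi X]\otimes_\Lambda(\widehat\Lambda/\Lambda).
\]
It vanishes when $X$ is a shift of $R$, and hence when $X$ is a finite sum of shifts of $R$. Since $R\otimes\Q$ is semisimple, every $X\in\cC$ is rationally a retract of such a sum $X_0$. So there are maps $b\colon X\to X_0$ and $a\colon X_0\to X$ with $ab=N\cdot\id_X$ for some integer $N>0$. Then
\[
N\bar\beta_X=\bar\beta_X\circ F(ab)=\Phi(a)\circ\bar\beta_{X_0}\circ F(b)=0 .
\]
As $\bar\beta_X$ lies in a $\Q$-vector space, it is zero.

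Thus $\beta$ is an exact natural transformation $hF\to\Phi$. The cone of $\beta_X$ is annihilated by the faithful functor $\Gamma$, so $\beta_X$ is an isomorphism.
\end{proof}

\section{Spectra, cobordism and equivariant spectra}\label{sec:applications}

We conclude with the applications stated in the introduction.

\begin{corollary}\label{cor:sphere}
Let $\cC$ be the $\infty$-category of finite spectra, or of finite $p$-local spectra.
\begin{enumerate}
\item $\cC$ is strongly rigid.
\item Every exact self-equivalence of $h\cC$ is isomorphic, as an exact functor, to $\Sigma^k$ for some $k\in\Z$.
\item For $Z\in\cC$, evaluation at the unit is a bijection from the set of natural transformations $\id\to Z\otimes-$ on $h\cC$ to $\pi_0Z$. In particular, the graded center of $h\cC$ is $\pi_*\Sph$, respectively $\pi_*\Sph_{(p)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm:arith} applies to $\Sph$ and $\Sph_{(p)}$, by Serre's finiteness theorem and Example \ref{ex:suspension}. This gives (1).

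Every exact endofunctor of $\cC$ has the form $Z\otimes-$. It is an equivalence only if $Z$ is invertible, that is, a sphere. So (2) follows from (1).

The spectrum of natural transformations $\id\to Z\otimes-$ on $\cC$ is $Z$. By Theorem \ref{thm:arith}(1), every natural transformation on $h\cC$ is therefore multiplication by an element of $\pi_0Z$, and evaluation at the unit recovers this element. Taking $Z$ to be a sphere gives the graded center.
\end{proof}

\begin{remark}
Let $\Phi$ be an exact self-equivalence of the whole stable homotopy category $h\Sp$. By (2), there is a $k$ such that $\Phi X$ and $\Sigma^kX$ represent isomorphic functors on finite spectra, naturally in $X$. By Adams's representability theorem \cite{Ada71}, we get $\Phi X\cong\Sigma^kX$ for every spectrum $X$, naturally modulo phantom maps. We do not know whether the isomorphisms can be chosen to be natural in $h\Sp$.
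\end{remark}

\begin{corollary}\label{cor:examples}
For each of the following $\infty$-categories $\cE$, the subcategory $\cE^\omega$ of compact objects is strongly rigid, and the conclusion of Corollary \ref{cor:large} holds for $\cE\simeq\Ind(\cE^\omega)$.
\begin{enumerate}
\item $\LMod(\MU)$ and $\LMod(\BP)$.
\item Genuine $G$-spectra and genuine $p$-local $G$-spectra, for a finite group $G$ and any prime $p$.
\item $\Fun(B,\Sp^\wedge_p)$, for a connected space $B$ with countable homotopy groups.
\end{enumerate}
\end{corollary}
\begin{proof}
Case (1) follows from Proposition \ref{prop:rings}(1) and Example \ref{ex:regular}.

In case (2), the object $\bigoplus_{H\leq G}\Sigma^\infty_+G/H$ is a compact generator. By \cite{SS03} we have $\cE\simeq\LMod(R)$, where $R$ is the opposite of its endomorphism ring spectrum. By the tom Dieck splitting, the underlying spectrum of $R$ is a finite sum of spectra $\Sigma^\infty_+BK$ for finite groups $K$, or the $p$-localization of such a sum. So $R$ is connective, its homotopy groups are finitely generated over $\Z$ or $\Z_{(p)}$, and $R\otimes\Q$ is concentrated in degree $0$. The modules over $R\otimes\Q$ are the rational Mackey functors, which form a semisimple category \cite[Appendix A]{GM95}. By Example \ref{ex:suspension}, Theorem \ref{thm:arith} applies.

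In case (3), $\cE$ is the category of $p$-complete modules over $R=\Sigma^\infty_+\Omega B$. This is equivalent to the category of $p$-power torsion modules, which is $\Ind(\Perf(R)_{\{p\}})$. The homotopy groups of $R$ are countable, so we conclude by Proposition \ref{prop:rings}(2) and Example \ref{ex:suspension}.
\end{proof}

\begin{remark}
Condition (D2) cannot be dropped from Theorem \ref{thm:main}. The category $\Perf(\BP\langle n\rangle)$ is countable and has a bounded weight structure, so it satisfies (D1). For $n\geq1$ and $p$ large, the algebraic model of \cite{PP21} shows that it is not rigid. In this case $\pi_*\BP\langle n\rangle$ has only $n$ polynomial generators, and the argument of Example \ref{ex:regular} stops at $\Ext^n$.
\end{remark}

\appendix

\section{Presenting an \texorpdfstring{$\infty$}{infinity}-category by a poset}\label{sec:app}

It is well known that every $\infty$-category is a localization of a poset; see \cite[Section 6.3.7]{Kerodon} and \cite[Section 7.3]{Cis19}. We need some control over the poset, so we include a proof.

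We call a map of simplicial sets $A\to B$ a \emph{localization} if it exhibits $B$ as $A[W^{-1}]$ for some set of edges $W$, up to categorical equivalence. Localizations are cofinal \cite[Proposition 7.1.10]{Cis19}. They are closed under homotopy colimits in the arrow category, by their universal property. For a poset $J$, let $\sd J$ be the poset of finite nonempty chains in $J$, with its last vertex map $\max\colon\sd J\to J$.

For a simplicial set $K$, let $P(K)$ be the set of pairs $(S,\sigma)$, where $S\subseteq\N$ is finite and nonempty and $\sigma\colon N(S)\to K$ is a map. We order these pairs by restriction. Define $\pi\colon NP(K)\to K$ by sending a chain $(S_0,\sigma_0)\leq\dots\leq(S_r,\sigma_r)$ to the simplex $\sigma_r(\max S_0,\dots,\max S_r)$.

\begin{proposition}\label{prop:poset}
Let $K$ be a simplicial set and $J$ a poset.
\begin{enumerate}
\item The maps $\max\colon\sd J\to J$ and $\pi\colon NP(K)\to K$ are localizations.
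\item Each element of $P(K)$ has finitely many predecessors. If $K$ is countable, then so is $P(K)$.
\item If $J$ is finite and $\sigma\colon N(J)\to K$ is a map, then $\sd J$ embeds as a downward closed subset of $P(K)$ on which $\pi$ is given by $\sigma\circ\max$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (2) is clear. For (3), choose an injective order preserving map $J\to\N$ and send a chain $c$ to $(c,\sigma|_c)$.

For (1), note that both barycentric subdivision and $K\mapsto NP(K)$ preserve colimits and monomorphisms of simplicial sets. For the latter this holds because the set of $r$-simplices of $NP(K)$ is the disjoint union of the sets $\Hom(N(S_r),K)$ over all chains $S_0\subseteq\dots\subseteq S_r$. By skeletal induction it therefore suffices to treat simplices.

The map $\max\colon\sd[m]\to[m]$ has the fully faithful right adjoint $i\mapsto\{0,\dots,i\}$, so it is a localization. This proves the first claim for all $J$.

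For the second claim, observe that $P(\Delta^m)=\sd J$, where $J=\N\times[m]$ is ordered by declaring $(a,i)<(b,j)$ if $a<b$ and $i\leq j$. The map $\pi$ is the composite of $\max$ with the projection $q\colon J\to[m]$. Every edge of $J$ lifts to $\sd J$, so it remains to show that $q$ is a localization at the set $W$ of edges that it sends to identities.

Let $J_a\subseteq J$ consist of the pairs with first coordinate less than $a$, and define $s_a\colon[m]\to J_{a+m+1}$ by $s_a(i)=(a+i,i)$. Then $qs_a=\id$, and there is a natural transformation with components in $W$ from the inclusion $J_a\to J_{a+m+1}$ to $s_aq$. So the colimit of the sequence
\[
J_a[W^{-1}]\xrightarrow{\,q\,}[m]\xrightarrow{\,s_a\,}J_{a+m+1}[W^{-1}]\xrightarrow{\,q\,}[m]\longrightarrow\cdots
\]
is both $J[W^{-1}]$ and $[m]$, and the resulting equivalence is induced by $q$.
\end{proof}

\begin{thebibliography}{EKMM97}

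\bibitem[Ada71]{Ada71} J.~F.~Adams, \emph{A variant of E.~H.~Brown's representability theorem}, Topology \textbf{10} (1971), 185--198.

\bibitem[Arl20]{Arl20} K.~Arlin, \emph{On the $\infty$-categorical Whitehead theorem and the embedding of quasicategories in prederivators}, Homology Homotopy Appl. \textbf{22} (2020).

\bibitem[BL24]{BL24} J.~Beardsley and T.~Lawson, \emph{Skeleta and categories of algebras}, Adv. Math. \textbf{457} (2024).

\bibitem[CNS26]{CNS26} A.~Canonaco, A.~Neeman and P.~Stellari, \emph{Metrics on triangulated categories and their enhancements}, arXiv:2607.12865.

\bibitem[Cis19]{Cis19} D.-C.~Cisinski, \emph{Higher categories and homotopical algebra}, Cambridge University Press, 2019.

\bibitem[Cor69]{Cor69} A.~L.~S.~Corner, \emph{Endomorphism algebras of large modules with distinguished submodules}, J. Algebra \textbf{11} (1969), 155--185.

\bibitem[EKMM97]{EKMM} A.~D.~Elmendorf, I.~Kriz, M.~A.~Mandell and J.~P.~May, \emph{Rings, modules, and algebras in stable homotopy theory}, American Mathematical Society, 1997.

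\bibitem[Fra96]{Fra96} J.~Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint, 1996.

\bibitem[Fre66]{Fre66} P.~Freyd, \emph{Stable homotopy}, Proceedings of the Conference on Categorical Algebra (La Jolla, 1965), Springer, 1966, 121--172.

\bibitem[Gra66]{Gra66} B.~Gray, \emph{Spaces of the same $n$-type, for all $n$}, Topology \textbf{5} (1966), 241--243.

\bibitem[GM95]{GM95} J.~P.~C.~Greenlees and J.~P.~May, \emph{Generalized Tate cohomology}, Mem. Amer. Math. Soc. \textbf{113} (1995), no.~543.

\bibitem[HR92]{HR92} M.~J.~Hopkins and D.~C.~Ravenel, \emph{Suspension spectra are harmonic}, Bol. Soc. Mat. Mexicana \textbf{37} (1992), 271--279.

\bibitem[Kel91]{Kel91} B.~Keller, \emph{Derived categories and universal problems}, Comm. Algebra \textbf{19} (1991), 699--747.

\bibitem[Kra20]{Kra20} H.~Krause, \emph{Completing perfect complexes}, with appendices by T.~Barthel and B.~Keller, Math. Z. \textbf{296} (2020), 1387--1427.

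\bibitem[Lin76]{Lin76} T.~Y.~Lin, \emph{Duality and Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. \textbf{56} (1976), 291--299.

\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lur]{Kerodon} J.~Lurie, \emph{Kerodon}, \url{https://kerodon.net}.

\bibitem[Mar74]{Mar74} H.~R.~Margolis, \emph{Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. \textbf{43} (1974), 409--415.

\bibitem[Mar83]{Mar83} H.~R.~Margolis, \emph{Spectra and the Steenrod algebra}, North-Holland, 1983.

\bibitem[NP26]{NP26} T.~Nikolaus and P.~P\"utzst\"uck, \emph{Unbounded weight structures: (re)construction and completion}, arXiv:2605.00783.

\bibitem[Pat16]{Pat16} I.~Patchkoria, \emph{Rigidity in equivariant stable homotopy theory}, Algebr. Geom. Topol. \textbf{16} (2016), 2159--2227.

\bibitem[PP21]{PP21} I.~Patchkoria and P.~Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

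\bibitem[Roi07]{Roi07} C.~Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. \textbf{11} (2007), 1855--1886.

\bibitem[Sch07]{Sch07} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. \textbf{166} (2007), 837--863.

\bibitem[SS03]{SS03} S.~Schwede and B.~Shipley, \emph{Stable model categories are categories of modules}, Topology \textbf{42} (2003), 103--153.

\bibitem[Sos19]{Sos19} V.~Sosnilo, \emph{Theorem of the heart in negative $K$-theory for weight structures}, Doc. Math. \textbf{24} (2019), 2137--2158.

\end{thebibliography}

\end{document}
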